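\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Long-time asymptotics for non-integrable coupled nonlinear
Schr\"odinger equations with large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bfseries Abstract.} We prove the Zakharov--Manakov asymptotic formula for
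defocusing coupled cubic Schr\"odinger equations on the line, with arbitrary
coupling constants and Schwartz data of arbitrary size. The formula holds in
$L^2$. Outside a closed null set of velocities it holds locally uniformly, with
a smooth profile and error $O(t^{-3/2+\eps})$. No Lax pair is used. For a
general defocusing gauge-invariant quartic Hamiltonian we show that all first
integrals of the limit ODE converge, and that the solution follows a single
orbit of this ODE on almost every ray whose Lyapunov exponent is below $1/16$.
\end{quote}

\section{Introduction}

Zakharov and Manakov \cite{ZM} found that a solitonless solution of the
nonlinear Schr\"odinger (NLS) equation behaves at large times like a free wave
whose phase is corrected by a multiple of $\ln t$. Their formula needs no
smallness of the data, and the steepest descent method of Deift and Zhou
\cite{DZ1,DZ2} proves it with uniform error bounds. The method was later carried
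over to equations for several interacting waves, which have $3\times3$ Lax
pairs. Geng and Liu \cite{GL} studied the Manakov system. The Sasa--Satsuma
equation was studied by Guo, Liu and Wang \cite{GLW}, whose paper is our
starting point, and by Liu, Geng and Xue \cite{LGX}. See \cite{HL,XF,HLS} for
the Painlev\'e sector and for solitons. All these works rest on a matrix
Riemann--Hilbert problem, which is available only for exceptional values of the
coefficients.

For example, the Sasa--Satsuma equation is the case $(a,b)=(6,3)$ of the higher
order NLS equation $u_t=u_{xxx}+a|u|^2u_x+bu(|u|^2)_x$ of fibre optics
\cite{KH}. The two stationary points in \cite{GLW} correspond to two waves with
the same group velocity. Put $u=u_1\e^{\ii\varphi}+\bar u_2\e^{-\ii\varphi}$
with $\varphi=\kappa x-\kappa^3t$. Formally, the envelopes obey
\[
(\partial_t+3\kappa^2\partial_x)u_1
=3\ii\kappa\,\partial_x^2u_1+\ii\kappa(a|u_1|^2+2b|u_2|^2)u_1
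\]
and the same equation with the indices exchanged. After a change of variables
this is a coupled NLS system
\begin{equation}\label{cnls}
\ii\partial_tu_j+\partial_x^2u_j=\sum_{k=1}^n\beta_{jk}|u_k|^2u_j,
\qquad \beta_{jk}=\beta_{kj}\in\R .
\end{equation}
It is integrable only when the ratio $2b/a$ of cross- to self-coupling is $1$ or
$0$ \cite{ZS}, which are exactly the Sasa--Satsuma and Hirota cases. In a
birefringent fibre the ratio is $2/3$ \cite{Me}. One would therefore like to
know whether the large-data asymptotics survive when integrability is lost.

In this paper we consider \eqref{cnls} and, more generally, the Cauchy problem
\begin{equation}\label{eq}
\ii u_t+u_{xx}=F(u),\qquad F=\partial H/\partial\bar z,\qquad
u(\cdot,0)=u_0\in\mathcal S(\R;\C^n).
\end{equation}
Here $H$ is a real polynomial on $\C^n$, homogeneous of degree two in $z$ and of
degree two in $\bar z$. The solution is global and remains in the Schwartz
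class, by the same arguments as for $n=1$ \cite{Ca}. We assume throughout that
\begin{equation}\label{hyp}
H(z)>0\ \text{ for all }z\ne0,\qquad\text{or}\qquad
\sup_{t\ge1}\,t\|u(t)\|_{L^4}^4<\infty .
\end{equation}
The first alternative is the defocusing case, and it puts no condition on
$u_0$. The second allows any sign, and plays the part of the assumption that
there are no solitons.

Without integrability, the asymptotics are well understood for small data. See
\cite{HN,LS} for one equation and \cite{MSU,Ma} for systems. The large-data
results known to us concern one equation. They treat small higher order
perturbations of the integrable NLS equation \cite{DZ3}, special strongly
chirped data \cite{CN}, the final-state problem \cite{KM,SW}, or solutions that
are assumed to obey an $L^\infty$ bound \cite{GO}. We know of no published
asymptotic formula that covers all large data for a non-integrable system
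\eqref{cnls}.

Our main result is Theorem \ref{main}. For the defocusing system \eqref{cnls} it
says that for every $u_0$ there are a closed set $\mathcal Z\subset\R$ of
measure zero and a smooth function $A:\R\setminus\mathcal Z\to\C^n$ such that,
for every $\eps>0$,
\begin{equation}\label{zm}
u_j(x,t)=\frac{A_j(x/t)}{\sqrt t}
\exp\Big(\frac{\ii x^2}{4t}-\ii\sum_k\beta_{jk}|A_k(x/t)|^2\ln t\Big)
+O(t^{-3/2+\eps}).
\end{equation}
The estimate is uniform for $x/t$ in compact subsets of
$\R\setminus\mathcal Z$, and the error also tends to zero in $L^2(\R)$. For
general $H$ the logarithmic phase is replaced by the flow of
$\ii\dot z=F(z)$ in the time $\ln t$. This flow need not be integrable, and its
Lyapunov exponents enter the statement. We do not prove that $\mathcal Z$ is
empty, and we make no claim about the third order equation, which served above
only as motivation.

The pseudo-conformal law \cite{GV,TY} is the only strong a priori estimate at
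our disposal. It does not bound $\sqrt t\,|u|$. We therefore treat the limit
$t\to\infty$ as a problem of partial regularity, in the spirit of Caffarelli,
Kohn and Nirenberg \cite{CKN}. There is no parabolic smoothing here, and fast
waves carry disturbances from bad rays to good ones. We deal with them in two
steps. First we discard neighbourhoods of the bad rays that are much wider than
the parabolic scale. A Sobolev seminorm of order below $1/2$ shows that the
discarded set is small. Then we prove an approximate finite speed of
propagation, which shows that each remaining ray has a neighbourhood of good
rays. The corrected energies in Lemma \ref{high} follow the method of
\cite{CKSTT}. The constant coefficient case of our local model extends a linear
estimate of Banica and Vega \cite{BV}, and the final comparison with an ODE is
as in \cite{LS}.

The paper is arranged as follows. Section 2 rewrites the problem in ray
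variables and proves the global estimates. Section 3 contains the multiscale
analysis and the asymptotic formula. The estimate for the local model is proved
in the Appendix.

\section{The problem in ray variables}

We write $\|\cdot\|$ and $\|\cdot\|_J$ for the norms of $L^2(\R)$ and $L^2(J)$,
and $\Delta_hf=f(\cdot+h)-f$. Fix $\phi,\psi\in C_c^\infty(-1,1)$ with
$\phi,\psi\ge0$, $\int\phi=1$ and $\sum_{j\in\Z}\psi(y-j)^2=1$. Put
$\phi_r=r^{-1}\phi(\cdot/r)$.

\subsection{The limit system and its first integrals}

Define $v$ by
\[
u(x,t)=t^{-1/2}\e^{\ii x^2/4t}\,v(y,s),\qquad y=x/t,\quad s=1/t.
\]
Then \eqref{eq} becomes
\begin{equation}\label{v}
\ii v_s=v_{yy}-s^{-1}F(v),\qquad 0<s\le1,
\end{equation}
and we must describe $v$ as $s\to0$. Equation \eqref{v} is invariant under
translations in $y$ and under the scaling $(y,s)\mapsto(ry,r^2s)$.

Let $\Phi_\tau$ be the flow of the limit system $\ii\dot z=F(z)$. It preserves
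$|z|^2$ and $H$. The solutions of \eqref{v} that do not depend on $y$ are
$\Phi_{-\ln s}(z)$. Fix any finite vector $G=(G_1,G_2,\dots)$ of smooth real
first integrals with $G_1=|z|^2$, for instance $G=(|z|^2,H)$. Its level sets are
compact and invariant. For $g$ in the closed set $G(\C^n)$ define the Lyapunov
exponent
\begin{equation}\label{Lam}
\Lambda(g)=\lim_{T\to\infty}\frac1T
\ln\max\{|D\Phi_\tau(z)|:\ G(z)=g,\ |\tau|\le T\}.
\end{equation}
The limit exists by submultiplicativity. Suppose $\Lambda(g^*)<\lambda_0$. Then
for some $T$ the maximum in \eqref{Lam} is less than $\e^{\lambda_0T}$, and by
compactness the same holds on nearby level sets. Hence there are
$\delta,C_0>0$ such that
\begin{equation}\label{K}
|D\Phi_\tau(z)|\le C_0\e^{\lambda_0|\tau|}\quad\text{for }\tau\in\R,\quad
z\in\K:=\{|G-g^*|\le\delta\}.
\end{equation}
In particular $\Lambda$ is upper semicontinuous.

We say that the system is of \emph{phase type} if $F(z)=Q(z)z$, where $Q$ is a
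Hermitian matrix polynomial that is constant along the orbits of $\Phi$. Then
\[
\Phi_\tau(z)=\e^{-\ii\tau Q(z)}z .
\]
On bounded sets all derivatives of this map grow at most polynomially in
$\tau$, so $\Lambda\equiv0$. System \eqref{cnls} is of phase type, with diagonal
$Q$. So is the spin-1 Gross--Pitaevskii system with arbitrary constants, for
which $Q(z)=c_0|z|^2+c_2\sum_a(z^*S_az)S_a$ and $S_1,S_2,S_3$ are the spin
matrices.

\subsection{Global estimates and the limit of the first integrals}

In this subsection the constants may depend on the solution.

\begin{lemma}\label{pc}
We have $\|v(s)\|=\|u_0\|$ and, for $0<s\le1$,
\[
s\|v_y\|^2+\|v\|_{L^4}+\|yv\|+s^{1/6}\|v\|_{L^\infty}\le C,
\qquad \int_0^1\|v_y\|^2\dd s<\infty .
\]
\end{lemma}

\begin{proof}
The first statement is conservation of mass. The energy identity for \eqref{v}
is the pseudo-conformal law
\[
\frac{\mathrm d}{\mathrm ds}\Big(s\|v_y\|^2+\int H(v)\dd y\Big)=\|v_y\|^2 .
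\]
Integrate it from $s$ to $1$, and note that
$\|v\|_{L^4}^4=t\|u\|_{L^4}^4$. Under either alternative in \eqref{hyp} we get
the bounds for $s\|v_y\|^2$, $\|v\|_{L^4}$ and the integral. The other two follow
from $\|v\|_{L^\infty}^3\le3\|v\|_{L^4}^2\|v_y\|$ and
$\big|\partial_s\|yv\|^2\big|\le4\|yv\|\|v_y\|$.
\end{proof}

\begin{lemma}\label{high}
For every $m\ge1$ we have $\|\partial_y^mv\|\le C_ms^{-5m/6}$. Moreover, with
$\nu=11/13$, every interval $J$ of length at least $s^\nu$ satisfies
\begin{equation}\label{bern}
\|\partial_y^{m+1}v(s)\|_J\le C_m\big(s^{-\nu}\|\partial_y^mv(s)\|_J+1\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\int H(v)\dd y$ as the integral of a fixed four-linear form in
$\hat v(\xi_1)$, $\overline{\hat v(\xi_2)}$, $\hat v(\xi_3)$,
$\overline{\hat v(\xi_4)}$ over the hyperplane $\xi_1-\xi_2+\xi_3-\xi_4=0$. Let
$\mathcal H[\pi]$ be the same integral with a polynomial $\pi(\xi)$ inserted,
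and put $\pi_m=\xi_1^{2m}-\xi_2^{2m}+\xi_3^{2m}-\xi_4^{2m}$. By \eqref{v},
\[
\partial_s\|\partial_y^mv\|^2=-\ii s^{-1}\mathcal H[\pi_m].
\]
The linear part of \eqref{v} contributes $\ii\mathcal H[\pi_1\pi]$ to
$\partial_s\mathcal H[\pi]$. On the hyperplane
$\pi_1=-2(\xi_1-\xi_2)(\xi_3-\xi_2)$, and $\pi_m$ vanishes when either factor
does. So $\pi_m/\pi_1$ is a homogeneous polynomial of degree $2m-2$. With
$\mathcal Q_m=\mathcal H[\pi_m/\pi_1]$ we obtain
\begin{equation}\label{mod}
\partial_s\big(\|\partial_y^mv\|^2+s^{-1}\mathcal Q_m\big)
=s^{-2}(\mathcal S_m-\mathcal Q_m).
\end{equation}
Here $\mathcal Q_m$ and $\mathcal S_m$ are sums of integrals of products of four
and six components of $v,\bar v$ respectively, with $2m-2$ derivatives in total.

Let $m\ge2$. Integrate by parts until no factor carries more than $m-1$
derivatives. The H\"older and Gagliardo--Nirenberg inequalities and Lemma
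\ref{pc} give
\[
|\mathcal Q_m|+|\mathcal S_m|
\le C\big(\|v\|_{L^\infty}^2+\|v\|_{L^\infty}^4\big)\|\partial_y^{m-1}v\|^2
\le Cs^{-2/3}\|\partial_y^{m-1}v\|^2 .
\]
Integrating \eqref{mod} from $s$ to $1$ proves the first claim by induction. The
case $m=1$ is contained in Lemma \ref{pc}.

If $|J|\ge1/N$, then $\|f'\|_J\le C_q(N\|f\|_J+N^{1-q}\|f^{(q)}\|_J)$. Take
$f=\partial_y^mv$, $N=s^{-\nu}$ and $q$ large. Since $\nu>5/6$, this gives
\eqref{bern}.
\end{proof}

\begin{theorem}\label{integrals}
As $s\to0$, $G(v(\cdot,s))$ converges locally in measure to a function
$g:\R\to G(\C^n)$. Moreover $|v(\cdot,s)|^2\to g_1$ in $L^1(\R)$.
\end{theorem}

\begin{proof}
We may assume $u_0\ne0$. Let $\tilde G$ be a smooth first integral with compact
support. Put $f=\tilde G(v)$ and $D(s)=\int_0^s\|v_y\|^2\dd s'$. The nonlinear
term drops out of $f_s$, so
\[
f_s=\partial_y\big[D\tilde G(v)(-\ii v_y)\big]-D^2\tilde G(v)(v_y,-\ii v_y).
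\]
Hence $f(s)$ has a limit $f_0\in L^\infty$ in the sense of distributions, and
\[
f(s)-f_0=\partial_yf_1+f_2,\qquad
\|f_1\|\le C\sqrt{sD(s)},\qquad \|f_2\|_{L^1}\le CD(s).
\]
Take $r=\sqrt s\,D(s)^{1/4}$ and write
\[
f(s)-f_0=[f(s)-\phi_r*f(s)]+\phi_r*\partial_yf_1+\phi_r*f_2+[\phi_r*f_0-f_0].
\]
The first two terms are $O(D(s)^{1/4})$ in $L^2$, by Lemma \ref{pc}. The last
two tend to zero in $L^1_{\rm loc}$. Thus $f(s)\to f_0$ in $L^1_{\rm loc}$.

Apply this to the components of $G$ multiplied by cutoffs in $|z|^2$. Since
$|\{|v|>K\}|\le K^{-2}\|u_0\|^2$, the family $G(v(s))$ is locally Cauchy in
measure. The bounds on $\|v\|_{L^4}$ and $\|yv\|$ make $|v|^2$ uniformly
integrable and tight, so Vitali's theorem gives the last claim.
\end{proof}

\section{Long-time asymptotic analysis}

Call $y_0$ \emph{regular} if, on some open interval $J\ni y_0$, the function
$G(v(\cdot,s))$ converges uniformly and $s^{1/4}\|v_y(s)\|_J\to0$ as $s\to0$.
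Our main task is to show that almost every $y$ with $\Lambda(g(y))<1/16$ is
regular.

Fix $g^*\in G(\C^n)$ and numbers $\Lambda(g^*)<\lambda_0<\lambda<1/16$. Let
$\delta$ and $\K$ be as in \eqref{K}, and put
\[
K=\max_{z\in\K}|z|,\qquad p=\frac{6+16\lambda}{7}\in(0,1).
\]
We shall choose small constants $\theta,\eps_0,\eps_1,\eps_2$, in this order. In
Sections 3.1 and 3.2 the constants $C$ may depend on $\theta$ and on the objects
just fixed. They do not depend on the solution or on the scales $L$ and $r_0$
introduced below.

\subsection{The local model}

The model problem is the linearization of \eqref{v} about a slowly varying
family of orbits of the limit system. We denote the rescaled variables by
$(Y,S)$. The time $S$ decreases from $1$ to $\theta^2$.

\begin{theorem}\label{model}
For every sufficiently small $\theta>0$ there is $\eps_0>0$ with the following
property. Let $b:\R\to\K$ be smooth with $|b'|+|b''|\le\eps_0$, and let
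$B(Y,S)=\Phi_{-\ln S}(b(Y))$. Then the propagator $U(S,S')$ of the real-linear
equation
\begin{equation}\label{lin}
\ii w_S=w_{YY}-S^{-1}DF(B)w
\end{equation}
satisfies $\|U(S,S')\|_{L^2\to L^2}\le\Gamma:=\frac14\theta^{-2\lambda}$ for
$\theta^2\le S\le S'\le1$.
\end{theorem}

The proof is given in the Appendix. We fix such a $\theta\le1/16$. Let $V$ be a
smooth solution of \eqref{v} for $\theta^2\le S\le1$, and put
\[
b=\phi*V(\cdot,1),\qquad B=\Phi_{-\ln S}(b),\qquad R=V-B.
\]
We call an interval $I$ \emph{calm} if
\[
b(I)\subset\K,\qquad
\|b'\|_{L^\infty(I)}+\|b''\|_{L^\infty(I)}+\|R\|_{L^4_SL^\infty(I)}\le\eps_1 .
\]
For $|h|\le1$ let $\mathcal A_h=\int_0^1DF(V+\sigma\Delta_hV)\dd\sigma$. Then
$w=\Delta_hV$ solves $\ii w_S=w_{YY}-S^{-1}\mathcal A_hw$, and $w=V_Y$ solves
the same equation with $h=0$. We write $I[d]$ for the interval $I$ shortened by
$d$ at each end.

\begin{lemma}\label{linear}
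Let $\eps_1$ be small enough and let $I$ be calm. If $W$ is smooth, is supported
in $I[1]$, and solves $\ii W_S=W_{YY}-S^{-1}\mathcal A_hW+f$, then
\[
\sup_S\|W\|^2\le\tfrac14\theta^{-4\lambda}\|W(1)\|^2
+C\min\Big\{\int_{\theta^2}^1\|W\|\|f\|\dd S,\
\Big(\int_{\theta^2}^1\|f\|\dd S\Big)^2\Big\}.
\]
\end{lemma}

\begin{proof}
Compose $b$ with a smooth map $\R\to I$ that is the identity on $I[1]$ and whose
first two derivatives are bounded by absolute constants. Theorem \ref{model}
applies to the composition. The function $W$ solves the corresponding equation
\eqref{lin} with source $\tilde f=f-S^{-1}(\mathcal A_h-DF(B))W$. On $I[1]$,
\[
|\mathcal A_h-DF(B)|\le
C\big(\eps_1+\|R\|_{L^\infty(I)}+\|R\|_{L^\infty(I)}^2\big),
\]
and the time integral of the right side is at most $C\eps_1$. Differentiate
$\|U(S,S')W(S')\|^2$ in $S'$ and integrate over $[S,1]$. This gives
\[
\|W(S)\|^2\le\Gamma^2\|W(1)\|^2+2\Gamma^2\int_{\theta^2}^1\|W\|\|f\|\dd S'
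+C\eps_1\sup\|W\|^2 .
\]
Absorbing the last term gives the first bound, with $2\Gamma^2$ in front of
$\|W(1)\|^2$. Young's inequality then gives the second, with
$4\Gamma^2=\frac14\theta^{-4\lambda}$.
\end{proof}

We need two criteria for calmness. The first requires only a fractional norm at
the initial time and an \emph{average} of the gradient. For $L\ge1$ put
$I_m=[-mL,mL]$, $\psi_L=\psi(\cdot/L)$ and
\begin{equation}\label{ao}
\alpha^2=\int_{-1}^1\|\Delta_hV(1)\|_{I_4}^2\frac{\mathrm dh}{|h|^{1+p}},
\qquad
\omega^2=\frac1L\int_{\theta^2}^1\|V_Y\|_{I_4}^2\dd S .
\end{equation}

\begin{lemma}\label{cell}
There is $\eps_2>0$, independent of $L$, such that the following holds. If
$b(I_4)\subset\K$ and $\alpha,\omega\le\eps_2$, then $I_3$ is calm and, for
$\theta^2\le S\le1$ and $|h|\le1$,
\begin{align}
\|\psi_LR\|^2+\|\psi_LB_Y\|^2&\le C(\alpha^2+\omega^2/L),\label{c1}\\
\|\psi_L\Delta_hV(S)\|^2&\le\tfrac14\theta^{-4\lambda}\|\psi_L\Delta_hV(1)\|^2
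+C\omega^2\min\{|h|,1/L\}.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
The functions $R(\cdot,1)$, $b'$, $b''$ and $b'''$ are integrals of
$\Delta_hV(1)$ against bounded kernels on $|h|\le1$. Their norms in $L^2(I_4)$
are therefore at most $C\alpha$. It follows that
\begin{equation}\label{B}
\|b'\|_{L^\infty(I_4)}+\|b''\|_{L^\infty(I_4)}
+\|B_Y\|_{I_4}+\|B_{YY}\|_{I_4}\le C\alpha .
\end{equation}
For a cutoff $\chi(Y)$ supported in $I_4$ we have
\begin{equation}\label{R}
(\ii\partial_S-\partial_Y^2)(\chi R)
=\chi B_{YY}-S^{-1}\chi\,(F(V)-F(B))-2\chi'R_Y-\chi''R,
\end{equation}
and $|F(V)-F(B)|\le C(1+|R|^2)|R|$ on $I_4$.

We first cut off at places where the gradient is small. By the pigeonhole
principle there are unit intervals $T_-\subset[-4L,-3L]$ and
$T_+\subset[3L,4L]$ with $\int_{\theta^2}^1\|V_Y\|_{T_\pm}^2\dd S\le2\omega^2$.
Let $\chi$ equal $1$ between them and fall to $0$ across them. Put $Z=\chi R$
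and $\varpi(S)=\|R_Y\|_{T_-\cup T_+}$, so that
$\|\varpi\|_{L^2_S}\le C(\alpha+\omega)$. Since $R=Z$ at the inner endpoints of
$T_\pm$, we have $|R|\le\|Z\|_{L^\infty}+\varpi$ on the support of $\chi$. So
the right side of \eqref{R} has $L^2$ norm at most
\[
C\big(1+\varpi^2+\|Z\|_{L^\infty}^2\big)\|Z\|
+C\big(\alpha+\varpi+\|Z\|_{L^\infty}\big).
\]
Let $\mathcal N$ be the norm of $Z$ in $L^\infty_SL^2\cap L^4_SL^\infty$ on a
time interval $[S',S'']$ of length at most $\tau$. The Strichartz inequality
\cite{Ca} bounds $\mathcal N$ by a constant times the sum of $\|Z(S'')\|$ and
the $L^1_SL^2$ norm of the source. Thus
\[
\mathcal N\le C\|Z(S'')\|+C(\alpha+\omega)
+C(\tau^{3/4}+\eps_2^2)\mathcal N+C\mathcal N^3 .
\]
Choose $\tau$ small and then $\eps_2$ small. A continuity argument on at most
$1+1/\tau$ successive intervals gives
\begin{equation}\label{str}
\|R\|_{L^\infty_SL^2(I_3)}+\|R\|_{L^4_SL^\infty(I_3)}\le C(\alpha+\omega).
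\end{equation}
By \eqref{B} and \eqref{str}, $I_3$ is calm if $\eps_2$ is small.

Now take $\chi=\psi_L$ in \eqref{R}. By \eqref{B} and \eqref{str}, the first,
third and fourth terms on the right have $L^1_SL^2$ norm at most
$C(\alpha+\omega L^{-1/2})$. The second has $L^2$ norm at most
$C(1+\|R\|_{L^\infty(I_1)}^2)\|\psi_LR\|$. Gronwall's inequality and \eqref{B}
give \eqref{c1}.

Finally apply Lemma \ref{linear} to $W=\psi_L\Delta_hV$, for which
$f=-2\psi_L'\Delta_hV_Y-\psi_L''\Delta_hV$. We have
$\|W\|\le|h|\,\|V_Y\|_{I_2}$ and $\|f\|\le CL^{-1}\|V_Y\|_{I_2}$, and \eqref{c2}
follows.
\end{proof}

The second criterion is elementary.

\begin{lemma}\label{ode}
Let $|I|\ge2$ and $\theta^2\le S_*\le1$. Suppose that $|V|\le K+1$ on $I$ and
$\|V_Y\|_I\le\mu$ for $S_*\le S\le1$. Then, for these $S$,
\[
|b'|+|b''|+|R|\le C\mu\ \text{ on }I[1],\qquad
|V(Y,S)-\Phi_{-\ln S}(V(Y,1))|\le C\mu\ \text{ on }I.
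\]
\end{lemma}

\begin{proof}
The function $V$ varies by at most $\mu$ on each unit subinterval of $I$. Hence
on $I[1]$ the average $\tilde V=\phi*V$ satisfies
$|V-\tilde V|+|\tilde V_Y|+|\tilde V_{YY}|\le C\mu$ and
$\ii\tilde V_S=-S^{-1}F(\tilde V)+O(\mu)$. Gronwall's inequality gives
$|\tilde V-B|\le C\mu$, which proves the first claim. The second follows because
each point of $I$ lies within distance $1$ of $I[1]$.
\end{proof}

\subsection{Removal of the bad intervals}

Let $0<r_0\le1$. For $k\ge0$ put
\[
r_k=r_0\theta^k,\qquad s_k=r_k^2,\qquad L_k=\theta^{-3k/4},\qquad
\ell_k=r_kL_k=r_0^{3/4}s_k^{1/8}.
\]
Note that $\ell_{k+1}\le\ell_k/2$. At step $k$ we apply Section 3.1, with
$L=L_k$, to $V(Y,S)=v(c+r_kY,s_kS)$ for $c\in\ell_k\Z$. In the original
variables the functions $b,B,R$ become
\[
b_k=\phi_{r_k}*v(s_k),\qquad B_k=\Phi_{\ln(s_k/s)}(b_k),\qquad R_k=v-B_k.
\]
An interval of the $y$-axis is \emph{calm at step $k$} if its rescaled image is
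calm. We write $\alpha_{k,c}$ and $\omega_{k,c}$ for the quantities \eqref{ao}.

We define closed sets $\Omega_k$ by induction, starting from $\Omega_0=\R$. A
centre $c\in\ell_k\Z$ is \emph{admissible} if
$[c-5\ell_k,c+5\ell_k]\subset\Omega_k$. An admissible centre is \emph{good} if
it passes the three tests
\begin{equation}\label{tests}
\alpha_{k,c}\le\eps_2,\qquad\omega_{k,c}\le\eps_2,\qquad
\sup_{|y-c|\le4\ell_k}|G(b_k(y))-g^*|\le
\delta_k:=\Big(\frac34-\frac1{4(k+1)}\Big)\delta,
\end{equation}
and \emph{bad} otherwise. Let $\Omega_{k+1}$ be the set of $y$ such that every
$c\in\ell_k\Z$ with $|y-c|<\ell_k$ is good. Put $\Omega=\bigcap_k\Omega_k$.

\begin{proposition}\label{removal}
Let $\D=s_0\|v_y(s_0)\|^2+\int_0^{s_0}\|v_y\|^2\dd s$. Then
\[
\big|\{y:\ |G(v(y,s_0))-g^*|\le\delta/4\}\setminus\Omega\big|\le C\D .
\]
\end{proposition}

\begin{proof}
\emph{Decay on $\Omega_k$.} Define
\[
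e_k=\int_{-1}^1\|\Delta_{r_kh}v(s_k)\|_{\Omega_k}^2\frac{\mathrm dh}{|h|^{1+p}},
\]
so that $e_0\le C\D$. The intervals $|y-c|\le4\ell_k$ have bounded overlap.
Summing over admissible centres and undoing the scaling, we get
\begin{equation}\label{sums}
r_k\sum_c\alpha_{k,c}^2\le Ce_k,\qquad
\ell_k\sum_c\omega_{k,c}^2\le C\int_{s_{k+1}}^{s_k}\|v_y\|^2\dd s .
\end{equation}
The sum of $\psi((y-c)/\ell_k)^2$ over the good centres is at most $1$, equals
$1$ on $\Omega_{k+1}$, and vanishes outside $\Omega_k$. Sum \eqref{c2} over
these centres and integrate against $|h|^{-1-p}\dd h$. We have
$\int_{-1}^1\min\{|h|,1/L\}|h|^{-1-p}\dd h\le CL^{p-1}$, and the change from
$r_k$ to $r_{k+1}$ in the definition of $e_{k+1}$ gains a factor $\theta^p$.
Hence
\[
e_{k+1}\le\tfrac14\theta^{p-4\lambda}e_k+C\D L_k^{p-2}.
\]
Our choice of $p$ means that $\theta^{p-4\lambda}=(L_{k+1}/L_k)^{p-2}$.
Therefore
\begin{equation}\label{decay}
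e_k\le C\D L_k^{p-2}.
\end{equation}
Summing \eqref{c1} in the same way gives, for $k\ge1$,
\begin{equation}\label{decay2}
\int_{\Omega_k}E_k\dd y\le C\D L_k^{p-2},\qquad
E_k:=\big(|R_{k-1}|^2+r_k^2|\partial_yB_{k-1}|^2\big)\big|_{s=s_k}.
\end{equation}

\emph{Counting bad centres.} Let $N_k^{(i)}$ be the number of admissible centres
that fail the $i$-th test in \eqref{tests}. By \eqref{sums} and \eqref{decay},
\[
\ell_kN_k^{(1)}\le C\D L_k^{p-1},\qquad\sum_k\ell_kN_k^{(2)}\le C\D .
\]
Let $k\ge1$, and suppose that $c$ fails the third test at a point $y$. Then
$[y-r_k,y+r_k]\subset\Omega_k$. Since $G$ is a first integral,
$|G(B_{k-1}(y,s_k))-g^*|\le\delta_{k-1}$. Now $G$ is Lipschitz near $\K$ and
$\delta_k-\delta_{k-1}\ge\delta/(8k^2)$, so
\[
C^{-1}k^{-4}\le|b_k(y)-B_{k-1}(y,s_k)|^2
\le\frac C{r_k}\int_{y-r_k}^{y+r_k}E_k\dd y'.
\]
By \eqref{decay2} and bounded overlap, $\ell_kN_k^{(3)}\le Ck^4\D L_k^{p-1}$.
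Since $p<1$, these bounds are summable in $k$. Thus the sum of $\ell_k$ over all
bad centres of all steps is at most $C\D$, if we leave out those that fail the
third test at step $0$.

\emph{The discarded set.} If $y\notin\Omega_{k+1}$, then $y$ lies within
$\ell_k$ of a bad centre of step $k$, or within $6\ell_k$ of a point outside
$\Omega_k$. By induction, every $y\notin\Omega$ lies within $12\ell_j$ of a bad
centre of some step $j$. So, apart from a set of measure $C\D$, for each
$y\notin\Omega$ there is $y'$ with $|y-y'|\le16r_0$ and
$|G(b_0(y'))-g^*|>\delta/2$. If also $|G(v(y,s_0))-g^*|\le\delta/4$, then
\[
C^{-1}\le|b_0(y')-v(y,s_0)|^2
\le17r_0\int_{y-17r_0}^{y+17r_0}|v_y(y'',s_0)|^2\dd y''.
\]
The right side has integral at most $C\D$ in $y$. Chebyshev's inequality
completes the proof.
\end{proof}

\subsection{The remaining rays are regular}

From now on the constants may depend on the solution and on $r_0$. The next lemma
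says that at step $k$ a disturbance travels less than $d_k:=s_k^{1/7}$. This is
much smaller than $\ell_k$ when $k$ is large.

\begin{lemma}\label{speed}
The following holds for all large $k$, uniformly in intervals $J$ with
$|J|\ge5d_k$. Put $X=\max\{1,\|v_y(s_k)\|_J\}$ and $J(s)=J[d_k(1-s/s_k)]$. Then,
for $s_{k+1}\le s\le s_k$,
\begin{equation}\label{s1}
\|v_y(s)\|_{J(s)}\le CX\exp\Big(C\int_s^{s_k}
\|v(s')\|_{L^\infty(J(s'))}^2\frac{\mathrm ds'}{s'}\Big).
\end{equation}
If $J$ is calm at step $k$, then also
\begin{equation}\label{s2}
\|v_y(s_{k+1})\|_{J[2d_k]}\le\theta^{-2\lambda}X .
\end{equation}
\end{lemma}

\begin{proof}
Let $N=s_k^{-\nu}$, let $q$ be a large fixed integer, and put
\[
\mathcal E(s)=\sum_{j=1}^qN^{2-2j}\|\partial_y^jv(s)\|_{J(s)}^2 .
\]
By \eqref{bern}, $\mathcal E(s_k)\le CX^2$. As $s$ decreases, the endpoints of
$J(s)$ move inward with speed $s_k^{-6/7}$. This exceeds $2N$ for large $k$,
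because $\nu<6/7$. The contribution of each endpoint to $-\mathcal E'$ is
therefore at most
\[
\sum_{j=1}^qN^{2-2j}\big(2|\partial_y^jv||\partial_y^{j+1}v|
-2N|\partial_y^jv|^2\big)\le N^{1-2q}\|\partial_y^{q+1}v\|_{L^\infty}^2\le C.
\]
The last inequality holds for large $q$ by Lemma \ref{high}, because $\nu>5/6$.

For the nonlinear term we use
\[
\sum_{j=1}^qN^{2-2j}\|\partial_y^jF(v)\|_{J(s)}^2
\le C\|v\|_{L^\infty(J(s))}^4\,\mathcal E(s).
\]
To see this, rescale to $N=1$ and divide $J(s)$ into intervals of length between
$1$ and $2$. On each of them expand $F$ about the mean of $v$, and apply the
Poincar\'e inequality and the product estimate
$\|f_1f_2\|_{H^q}\le C(\|f_1\|_{L^\infty}\|f_2\|_{H^q}
+\|f_2\|_{L^\infty}\|f_1\|_{H^q})$. We conclude that
$-\mathcal E'\le C+Cs^{-1}\|v\|_{L^\infty(J(s))}^2\mathcal E$, which gives
\eqref{s1}.

If $J$ is calm, the exponential in \eqref{s1} is bounded, so
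$\|v_y(s)\|_{J[d_k]}\le CX$. Let $\chi$ be supported in $J[d_k]$ and equal to
$1$ on $J[2d_k]$, with $|\chi^{(j)}|\le Cd_k^{-j}$. The equation for
$W=\chi v_y$ has source $f=-2\chi'v_{yy}-\chi''v_y$. By \eqref{bern},
\[
\int_{s_{k+1}}^{s_k}\|f\|\dd s\le Cs_k\big(d_k^{-1}s_k^{-\nu}+d_k^{-2}\big)X
\le Cs_k^{1/91}X .
\]
After rescaling, Lemma \ref{linear} gives
$\|W(s_{k+1})\|\le(\frac12\theta^{-2\lambda}+Cs_k^{1/91})X$. This proves
\eqref{s2}.
\end{proof}

\begin{proposition}\label{regular}
Every $y_0\in\Omega$ is regular.
\end{proposition}

\begin{proof}
Let $J_k=[y_0-\ell_k,y_0+\ell_k]$. There is a good centre of step $k$ within
$\ell_k$ of $y_0$. So $|G(b_k)-g^*|\le3\delta/4$ on $J_k$, and $J_k$ is calm at
step $k$ by Lemma \ref{cell}. For large $k$ we have $J_{k+1}\subset J_k[2d_k]$.
Iterating \eqref{s2}, we find $C_*\ge1$ such that
\begin{equation}\label{cusp}
\|v_y(s_k)\|_{J_k}\le C_*s_k^{-\lambda}\quad\text{for all }k.
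\end{equation}

It remains to replace these shrinking intervals by a fixed one. The sequence
$\mu_k=C_*s_k^{1/4-\lambda}$ is summable. Let $k_1$ be large, and define
$\tilde J_{k_1}=J_{k_1}[d_{k_1}]$ and $\tilde J_{k+1}=\tilde J_k[4d_k]$. All
these intervals contain $J=(y_0-\ell_{k_1}/2,y_0+\ell_{k_1}/2)$. We claim that
for $k\ge k_1$,
\begin{equation}\label{ind}
\|v_y(s_k)\|_{\tilde J_k}\le C_*s_k^{-\lambda},\qquad
|G(v(\cdot,s_k))-g^*|\le7\delta/8\ \text{ on }\tilde J_k .
\end{equation}
The constants below do not depend on $k_1$. For $k=k_1$, \eqref{cusp} gives
$|v(s_k)-b_k|\le\mu_k$ on $\tilde J_k$. So \eqref{ind} holds, even with
$3\delta/4+C\mu_{k_1}$ in the second bound.

Assume \eqref{ind} up to step $k$, and let $s$ decrease from $s_k$ to $s_{k+1}$.
As long as $|v|\le K+1$ on $\tilde J_k(s)$, inequality \eqref{s1} and Lemma
\ref{ode} with $\mu=C\mu_k$ give
\begin{equation}\label{boot}
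\|v_y(s)\|_{\tilde J_k(s)}\le CC_*s_k^{-\lambda},\qquad
|v(y,s)-\Phi_{\ln(s_k/s)}(v(y,s_k))|\le C\mu_k\ \text{ on }\tilde J_k(s).
\end{equation}
The second bound implies $|v|\le K+1/2$. By continuity, \eqref{boot} holds on
all of $[s_{k+1},s_k]$. In particular $G(v(y,s))$ changes by at most $C\mu_k$
during step $k$. Summing over the steps gives the second part of \eqref{ind} for
$k+1$, if $k_1$ is large. By Lemma \ref{ode} and \eqref{ind}, the interval
$\tilde J_k[2d_k]$ is calm at step $k$. Applying \eqref{s2} to it gives the
first part.

Thus \eqref{boot} holds for all $k\ge k_1$. Hence $G(v(\cdot,s))$ converges
uniformly on $J$, and $\|v_y(s)\|_J=O(s^{-\lambda})$.
\end{proof}

The set of regular points is open. On it we take for $g$ the locally uniform
limit of $G(v)$, which is continuous. Since $\Lambda$ is upper semicontinuous,
the set
\[
\OO=\{y\text{ regular}:\ \Lambda(g(y))<1/16\}
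\]
is open as well.

\begin{proposition}\label{ae}
Almost every $y$ with $\Lambda(g(y))<1/16$ belongs to $\OO$.
\end{proposition}

\begin{proof}
Since $\int_0^1\|v_y\|^2\dd s<\infty$, there is a sequence $r_0\to0$ along which
$\D\to0$. The constant in Proposition \ref{removal} does not depend on $r_0$. By
that proposition, Proposition \ref{regular} and Theorem \ref{integrals}, almost
every $y$ with $|g(y)-g^*|<\delta/4$ is regular. Countably many such balls, with
varying $g^*$ and $\delta$, cover $\{\Lambda<1/16\}$.
\end{proof}

\subsection{The asymptotic formula}

\begin{lemma}\label{smooth}
Let $y_0\in\OO$ and $\Lambda(g(y_0))<\lambda<1/16$. Then
$\partial_y^jv(y,s)=O(s^{-2j\lambda})$ for every $j\ge1$, uniformly in a
neighbourhood of $y_0$.
\end{lemma}

\begin{proof}
Take $g^*=g(y_0)$. Choose an open interval $J\ni y_0$ such that
$s^{1/4}\|v_y\|_J\to0$, and $|G(v)-g^*|\le\delta/2$ on $J$ for small $s$. By
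Lemma \ref{ode}, every compact subinterval of $J$ is calm at all late steps. In
this proof each bound is asserted on every such subinterval.

Let $\chi\in C_c^\infty(J)$ and $W=\chi\partial_y^mv$. Then
$\ii W_s=W_{yy}-s^{-1}DF(v)W+f$. The source $f$ is the sum of the commutator
$-2\chi'\partial_y^{m+1}v-\chi''\partial_y^mv$ and of $s^{-1}\chi$ times cubic
products. Each product carries $m$ derivatives, shared by at least two factors.
By Lemma \ref{linear},
\[
\sup_{[s_{k+1},s_k]}\|W\|\le\tfrac12\theta^{-2\lambda}\|W(s_k)\|
+C\sup_{[s_{k+1},s_k]}s\|f\| .
\]
So if $s\|f\|=O(s^{-\sigma'})$ with $\sigma'\ge\lambda$, then
$\|W\|=O(s^{-\sigma'})$.

Suppose $\|v\|_{H^m}=O(s^{-\sigma})$. This is true for some $\sigma>0$ by Lemma
\ref{high}. By \eqref{bern}, the commutator contributes $O(s^{2/13-\sigma})$ to
$s\|f\|$. For $m=1$ there are no cubic products, and finitely many repetitions
give $\|v\|_{H^1}=O(s^{-\lambda})$.

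For $m\ge2$ write $\sigma=(2m-1)\lambda+\eta$ with $\eta>0$. Interpolation
between $H^1$ and $H^m$ gives, for $1\le j<m$,
\[
\|\partial_y^jv\|_{L^2}=O\big(s^{-(2j-1)\lambda-\frac{j-1}{m-1}\eta}\big),\qquad
\|\partial_y^jv\|_{L^\infty}=O\big(s^{-2j\lambda-\frac{j-1/2}{m-1}\eta}\big).
\]
Since $v$ is bounded, each cubic product is
$O(s^{-(2m-1)\lambda-\frac{2m-3}{2m-2}\eta})$ in $L^2$. Hence $\eta$ can be
replaced by $\max\{\eta-\frac2{13},\frac{2m-3}{2m-2}\eta\}$, and so by any
positive number. To remove $\eta$ altogether, run the argument with a slightly
smaller $\lambda$.
\end{proof}

Let $y_0$ and $\lambda$ be as in Lemma \ref{smooth}, and regard $v$ as a
function of $\tau=\ln t$. Equation \eqref{v} reads
$v_\tau=-\ii F(v)+\ii\e^{-\tau}v_{yy}$. For $y$ near $y_0$ and large $\tau'$ we
have $v\in\K$. By \eqref{K} and Lemma \ref{smooth},
\begin{equation}\label{var}
\frac{\partial}{\partial\tau'}\Phi_{\tau-\tau'}(v(\tau'))
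=D\Phi_{\tau-\tau'}(v(\tau'))\big(\ii\e^{-\tau'}v_{yy}(\tau')\big)
=O\big(\e^{\lambda|\tau-\tau'|-(1-4\lambda)\tau'}\big).
\end{equation}
Take $\tau=0$. Since $5\lambda<1$, the limit
\begin{equation}\label{A}
A(y)=\lim_{t\to\infty}\Phi_{-\ln t}\big(\sqrt t\,\e^{-\ii ty^2/4}u(ty,t)\big)
\end{equation}
exists locally uniformly on $\OO$, and $G(A)=g$ there. Integrating \eqref{var}
over $\tau'\ge\tau$ now gives
\begin{equation}\label{final}
v=\Phi_{\ln t}(A)+O(t^{-1+4\lambda})\quad\text{uniformly near }y_0 .
\end{equation}

Next, $|v-\Phi_{\ln t}(A)|^2$ tends to zero pointwise on $\OO$. It is bounded by
$2|v|^2+2g_1$, which converges in $L^1$ by Theorem \ref{integrals}. So it tends
to zero in $L^1(\OO)$.

Finally, suppose that the system is of phase type. Then $\OO$ has full measure by
Proposition \ref{ae}, and $\lambda>0$ can be taken as small as we please. The
derivatives of $\Phi_\tau$ grow polynomially. By Lemma \ref{smooth}, each
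$y$-derivative of \eqref{var} at $\tau=0$ is therefore locally
$O(\e^{-\tau'/2})$, and $A$ is smooth. We have proved the following theorem.

\begin{theorem}\label{main}
Let $u$ solve \eqref{eq} with $u_0\in\mathcal S(\R;\C^n)$. Assume that $H$ is
positive away from the origin, or more generally that \eqref{hyp} holds. Let $g$
be the limit in Theorem \ref{integrals}, and let $\Lambda$ be given by
\eqref{Lam}. Then there is an open set $\OO\subset\R$, equal to
$\{\Lambda(g)<1/16\}$ up to a null set, on which the limit \eqref{A} exists and
is continuous. With
\[
u_{as}(x,t)=\e^{\ii x^2/4t}\,\Phi_{\ln t}\big(A(x/t)\big),
\]
the following statements hold as $t\to\infty$.

{\rm(i)} For every compact $\mathcal I\subset\OO$ and every
$\lambda>\max_{\mathcal I}\Lambda(G(A))$,
\[
u(x,t)=\frac{u_{as}(x,t)}{\sqrt t}+O(t^{-3/2+4\lambda})
\quad\text{uniformly for }x/t\in\mathcal I .
\]

{\rm(ii)} $\|u(\cdot,t)-t^{-1/2}u_{as}(\cdot,t)\|_{L^2(t\OO)}\to0$.

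{\rm(iii)} If the system is of phase type, then $\mathcal Z=\R\setminus\OO$ is a
closed null set, $A\in C^\infty(\OO)$, $\|A\|=\|u_0\|$, every $\lambda>0$ is
allowed in {\rm(i)}, and
\[
u_{as}(x,t)=\e^{\ii x^2/4t}\,\e^{-\ii Q(A(x/t))\ln t}A(x/t).
\]
In particular, \eqref{zm} holds for every Schwartz solution of every defocusing
system \eqref{cnls}.
\end{theorem}

\begin{remark}\rm
Parts (i) and (ii) also apply to systems with four-wave mixing, whose components
keep exchanging energy. If $n=2$ and $G=(|z|^2,H)$, the Liouville--Arnold theorem
gives $\Lambda(g)=0$ at every regular value $g$ of $G$, whatever the amplitude.
For any $n$, Gronwall's inequality gives $\Lambda(g)\le C_Hg_1$, and hence
$|\R\setminus\OO|\le16C_H\|u_0\|^2$. We do not claim that the number $1/16$ is
optimal.
\end{remark}

\appendix
\section{Appendix. Proof of Theorem \ref{model}}

Write $DF(B)w=F_1w+F_2\bar w$. The matrix
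$F_1=(\partial_{\bar z_j}\partial_{z_k}H)(B)$ is Hermitian, so only $F_2$ can
change the $L^2$ norm.

\emph{Constant $b$.} In this step the constants do not depend on $\theta$.
Identify $\C^n$ with $\R^{2n}$. Then $U(S,S')$ is a Fourier multiplier, and its
symbol is the real fundamental matrix of
\begin{equation}\label{sym}
w_S=\ii\xi^2w+\ii S^{-1}(F_1w+F_2\bar w).
\end{equation}
For a solution of \eqref{sym} we have
$\partial_S|w|^2=2S^{-1}\re(\ii w^*F_2\bar w)$. Put $q=\re(w^*F_2\bar w)$. Since
$\partial_SF_2=O(1/S)$, we have
$q_S=-2\xi^2\re(\ii w^*F_2\bar w)+O(|w|^2/S)$, and so
\[
\partial_S\Big(|w|^2+\frac q{S\xi^2}\Big)=O\Big(\frac{|w|^2}{S^2\xi^2}\Big).
\]
Fix $M\ge1$ so large that $|q|\le M|w|^2/2$. In the range $S\xi^2\ge M$ the
bracket is comparable to $|w|^2$, and $\int S^{-2}\xi^{-2}\dd S\le1$. So in this
range $|w|$ changes by at most a constant factor.

For $\xi=0$, \eqref{sym} is the variational equation of the limit system. Hence,
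if $S\le S_1$ and $S_1\xi^2\le M$, Duhamel's formula and \eqref{K} show that
$f(S)=(S/S_1)^{\lambda_0}|w(S)|$ satisfies
\[
f(S)\le C_0f(S_1)+C_0\xi^2\int_S^{S_1}f(S'')\dd S''.
\]
Thus $f(S)\le C_0\e^{C_0M}f(S_1)$. Combining the two ranges, we get
\begin{equation}\label{frozen}
\|U(S,S')\|\le C_1(S'/S)^{\lambda_0}\le C_1\theta^{-2\lambda_0}
\end{equation}
for all constant $b\in\K$. Since $\lambda_0<\lambda$, every small $\theta$
satisfies $C_1\theta^{-2\lambda_0}+3\le\Gamma$. Fix such a $\theta$. From now on
$C$ may depend on $\theta$.

\emph{Variable $b$.} Take $\eps_0\le1$. The coefficients of \eqref{lin}, their
$S$-derivatives and their first two $Y$-derivatives are bounded. By Gronwall's
inequality, $U(S,S')$ has norm at most $C$ on $H^{-1}$, $L^2$ and $H^1$. Split
$w(S')$ into its parts with frequencies $|\xi|>N$ and $|\xi|\le N$, where
$N\ge1$. We estimate the two solutions separately.

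For the high frequency part,
\[
\|w(S)\|\,\|w(S)\|_{H^{-1}}\le CN^{-1}\|w(S')\|^2 .
\]
Put $\tilde w=(1-\partial_Y^2)^{-1}w$ and
$q=S^{-1}\re\int w^*F_2\overline{\tilde w}\dd Y$. Then
$|q|\le C\|w\|\|w\|_{H^{-1}}$. Use \eqref{lin}, two integrations by parts and
$\tilde w_{YY}=\tilde w-w$. This gives, first for smooth data and then by
density,
\begin{align*}
q_S&=-2S^{-1}\re\int\ii w^*F_2\bar w\dd Y+O(\|w\|\|w\|_{H^{-1}})\\
&=-\partial_S\|w\|^2+O(\|w\|\|w\|_{H^{-1}}).
\end{align*}
Hence $\|w(S)\|^2\le(1+C/N)\|w(S')\|^2$. Fix $N$ so that
$\|w(S)\|\le2\|w(S')\|$.

For the low frequency part, $\|w(S)\|_{H^1}\le CN\|w(S')\|$. Let $\ell\ge1$ and
$\psi_j=\psi(Y/\ell-j)$. Then $\psi_jw$ solves \eqref{lin} with $b$ replaced by
the constant $b(j\ell)$, and with a source $f_j$ that satisfies
\[
\Big(\sum_j\|f_j(S)\|^2\Big)^{1/2}\le C(\ell\eps_0+N/\ell)\|w(S')\|.
\]
By \eqref{frozen}, Duhamel's formula and $\sum_j\psi_j^2=1$,
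\[
\|w(S)\|\le\big(C_1\theta^{-2\lambda_0}+C\ell\eps_0+CN/\ell\big)\|w(S')\|.
\]
Choose $\ell$ large and then $\eps_0$ small, so that
$C\ell\eps_0+CN/\ell\le1$. Adding the two parts, we obtain
$\|U(S,S')\|\le C_1\theta^{-2\lambda_0}+3\le\Gamma$. \qed

\end{document}
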